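\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thmi}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\tr}{tr}

\title{\textsc{Preiss's theorem for $1$-codimensional measures\\ in Carnot groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

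\begin{document}
\maketitle

\paragraph*{Abstract}
We prove that every Carnot group $\G$, of homogeneous dimension $\Q$, carries a homogeneous distance for which a Radon measure is $C^1_\G$-rectifiable exactly when its $(\Q-1)$-density exists and is positive and finite almost everywhere. Any real analytic distance with a mild rotational symmetry will do, for instance that of Hebisch and Sikora. This solves Merlo's Density Problem in codimension $1$. We prove the same theorem for the Carnot--Carath\'eodory distance of the Heisenberg groups $\HH^n$.

\section*{Introduction}

In Euclidean spaces rectifiability can be read off the measure of small balls. Completing a line of work begun by A. S. Besicovitch, D. Preiss proved the following in \cite{Pr}.

\begin{thmi}[Preiss]\label{th:preiss}
Let $\phi$ be a Radon measure on $\R^n$ and let $k\in\{1,\dots,n\}$. The limit $\lim_{r\to0}r^{-k}\phi(B(x,r))$ exists in $(0,\infty)$ for $\phi$-almost every $x$ if and only if $\phi\ll\mathcal H^k$ and $\phi$ is concentrated on countably many $k$-dimensional $C^1$ submanifolds.
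\end{thmi}

Carnot groups have their own regular hypersurfaces, introduced by B. Franchi, R. Serapioni and F. Serra Cassano \cite{FSSC}. A \emph{$C^1_\G$-surface} is locally the zero set of a continuous function with continuous non-vanishing horizontal gradient. A Radon measure $\phi$ is \emph{$C^1_\G$-rectifiable} if $\phi\ll\mathcal H^{\Q-1}$ and $\phi$ is concentrated on countably many such surfaces. A. Merlo showed that this property is detected by blow-ups.

\begin{thmi}[Theorem 3.1, \cite{M2}]\label{th:MM}
Let $\G$ be a Carnot group with a homogeneous distance and let $\phi$ be a Radon measure. Suppose that at $\phi$-almost every point the lower and upper $(\Q-1)$-densities are positive and finite and all tangent measures are Haar measures of vertical hyperplanes. Then $\phi$ is $C^1_\G$-rectifiable.
\end{thmi}

To pass from Theorem \ref{th:MM} to an analogue of Theorem \ref{th:preiss} one must show that the existence of the density forces flat tangents, and this depends on the shape of the balls. Merlo did it in \cite{M1} for the Kor\'anyi distance of $\HH^n$. In \cite[\S3.2]{M2} he then posed the \emph{Density Problem}: does every Carnot group admit a distance for which the existence of the density characterises rectifiability?

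To our knowledge, the positive answers in non-commutative groups all concern the Kor\'anyi distance. They cover codimension $1$ in $\HH^n$ \cite{M1,M2} and the remaining exponents in $\HH^1$ \cite{CT,CMT,AM2}. Codimension $1$ is also settled in the parabolic space \cite{MMP}; see \cite{Mat26} for a recent survey. These proofs exploit the explicit quartic polynomial that defines the norm. The stronger hypothesis of unit Hausdorff density is studied in general groups in \cite{JM}.

Our main result answers the Density Problem for the exponent $\Q-1$ in all Carnot groups. We call a homogeneous distance \emph{analytic} if its norm is real analytic outside the origin. We call it \emph{radial} if the Lebesgue measure of the section $\{x\in B(0,1):x_1=v\}$, where $v$ lies in the first layer $V_1$, depends only on $\lvert v\rvert$; when $\dim V_1=2$ we also ask that it does not increase with $\lvert v\rvert$. The Kor\'anyi distance has both properties. So does the Hebisch--Sikora distance \cite{HS}, whose unit ball is a small Euclidean ball and which exists on \emph{every} Carnot group.

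\begin{thmi}\label{th:main}
Let $\G$ be a Carnot group endowed with an analytic radial homogeneous distance. For a Radon measure $\phi$ on $\G$ the following are equivalent:
\begin{itemize}
\item[(i)] $\lim_{r\to0}r^{-(\Q-1)}\phi(B(x,r))$ exists in $(0,\infty)$ for $\phi$-almost every $x$,
\item[(ii)] $\phi$ is $C^1_\G$-rectifiable.
\end{itemize}
\end{thmi}

The natural distance of the Heisenberg group is the Carnot--Carath\'eodory one. Its norm is transcendental and is singular along the centre, and its balls are not convex. Our second result covers this distance.

\begin{thmi}\label{th:cc}
For every $n\ge1$, the equivalence of Theorem \ref{th:main} holds in $\HH^n$ endowed with the Carnot--Carath\'eodory distance.
\end{thmi}

As in \cite{Pr}, the argument tolerates a small oscillation of the density ratios.

\begin{thmi}\label{th:ratio}
In the setting of Theorem \ref{th:main} or of Theorem \ref{th:cc} there is $\eta>0$ with the following property. If the lower and upper $(\Q-1)$-densities of $\phi$ satisfy $0<\Theta^*\le(1+\eta)\Theta_*<\infty$ almost everywhere, then $\phi\ll\mathcal H^{\Q-1}$ and $\phi$ is concentrated on countably many intrinsic Lipschitz graphs.
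\end{thmi}

\medskip
We now describe the proof. The tangents of a measure with density are \emph{uniform}: after normalisation, they give mass $r^{\Q-1}$ to every ball of radius $r$ centred on their support. Uniform measures need not be flat, even in $\R^4$ \cite{KoP}, and we do not try to classify them. By Preiss's connectedness argument, two facts suffice. Both hold for the distances of Theorems \ref{th:main} and \ref{th:cc}.

\begin{thmi}\label{th:gap}
A uniform measure that has a blow-down sufficiently close to a flat measure is flat.
\end{thmi}

\begin{thmi}\label{th:flat}
Every uniform measure has a sequence of rescalings, centred on its support, that converges to a flat measure.
\end{thmi}

For Theorem \ref{th:gap} we use a smoothed version of the function $x\mapsto\nu(B(x,r))$, which is constant on the support of $\nu$. Expanding it at large scales confines the support to a quadric, as in \cite{KoP,Pr,M1}. We need this only near flat measures, where the non-degeneracy of the quadric follows by continuity, whatever the step of $\G$. The quadric is then close to a double hyperplane, so it has two sheets, and a uniform measure has only enough mass for one of them. On the other hand the support cannot stop at a non-characteristic point. These two constraints force the quadric to be vertical, and a barycentre argument concludes. This replaces the curvature computations of \cite{M1}, whose results we do not use.

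For polynomial norms Theorem \ref{th:flat} follows from the analyticity of supports \cite{KiP,CT}. That method needs a power of the norm to be analytic at the origin. For general analytic norms we show instead that $\nu(B(x,r))$, as a function of the centre and the radius, has the unique continuation property of solutions of the wave equation. For the Carnot--Carath\'eodory distance we show that a counterexample would be stationary under contact flows. A blow-up then solves a second order equation, for which we prove a Liouville theorem.

\section*{Structure of the paper}

Section \ref{sec:prel} collects basic facts on uniform measures. Theorem \ref{th:gap} is proved in Section \ref{sec:gap} and Theorem \ref{th:flat} in Section \ref{sec:flat}. In Section \ref{sec:end} we deduce Theorems \ref{th:main}, \ref{th:cc} and \ref{th:ratio} and discuss their hypotheses. Appendix \ref{app} contains the estimates needed for the Carnot--Carath\'eodory distance.

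\section*{Notation}

\begin{tabular}{cl}
$\alpha$, $m$ & the numbers $\Q-1$ and $\dim V_1$,\\
$\lvert\cdot\rvert$, $\norm{\cdot}$ & Euclidean norm and homogeneous norm,\\
$\nu_{x,r}$ & rescaling of $\nu$ at the point $x$ and the scale $r$,\\
$\U$, $\U_\eta$ & uniform and almost uniform measures,\\
$W_e$, $\ell_e$ & vertical hyperplane with normal $e$ and its normalised Haar measure,\\
$\Delta(\nu)$ & distance of $\nu$ from the flat measures,\\
$F_\nu$, $b_\nu$, $q_\nu$ & potential of $\nu$ and the first two terms of its expansion at $0$.
\end{tabular}

\section{Preliminaries}\label{sec:prel}

In this section we fix the setting, recall what we need on tangent measures, and prove some elementary properties of uniform measures.

\subsection{Carnot groups}

We identify $\G$ with its stratified Lie algebra $V_1\oplus\dots\oplus V_s$ through the exponential map, write $x=(x_1,\dots,x_s)$, and fix a scalar product making the layers orthogonal. Then $x^{-1}=-x$ and:
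\[
(xy)_1=x_1+y_1,\qquad (xy)_2=x_2+y_2+\tfrac12[x_1,y_1],\qquad \delta_rx=(rx_1,\dots,r^sx_s).
\]
We let $\Q:=\sum_i i\dim V_i$, $\alpha:=\Q-1$ and $m:=\dim V_1$. We leave out the trivial case $\G=\R$, so $m\ge2$. A \emph{homogeneous distance} is a continuous distance $d(x,y)=\norm{x^{-1}y}$ with $\norm{\delta_rx}=r\norm x$, and $B(x,r)$ are its open balls. \emph{Throughout the paper, $d$ is either analytic and radial, or the Carnot--Carath\'eodory distance $d_{cc}$ of $\HH^n$.}

The horizontal gradient is defined by $\ip{\nabla_HP(x)}{v}=\frac{d}{dt}P(x(tv))|_{t=0}$ for $v\in V_1$. For $x,y$ in bounded sets, and with an error controlled by the $C^2$ norm of $P$, we have:
\begin{equation}\label{eq:first}
P(x\delta_\rho y)=P(x)+\rho\ip{\nabla_HP(x)}{y_1}+O(\rho^2).
\end{equation}
A polynomial is \emph{$2$-homogeneous} if it is the sum of a quadratic form in $x_1$ and a linear form in $x_2$. For a unit vector $e\in V_1$, the \emph{vertical hyperplane} $W_e:=\{\ip{x_1}{e}=0\}$ is a normal subgroup, and $\{\ip{x_1}{e}\ge0\}$ is called a \emph{vertical half-space}.

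\subsection{Densities and tangents}

For a Radon measure $\phi$ we set $\phi_{x,r}(A):=r^{-\alpha}\phi(x\delta_rA)$. The densities $\Theta_*(\phi,x)$ and $\Theta^*(\phi,x)$ are the lower and upper limits of $r^{-\alpha}\phi(B(x,r))$ as $r\to0$. The set $\Tan(\phi,x)$ of \emph{tangents} consists of the weak limit points of $\phi_{x,r}$ as $r\to0$. The \emph{blow-downs} of $\phi$ are the limit points of $\phi_{0,r}$ as $r\to\infty$.

\begin{definition}
For $\eta\ge0$, let $\U_\eta$ be the set of Radon measures $\nu$ such that $0\in\supp\nu$ and:
\[
r^\alpha\le\nu(B(x,r))\le(1+\eta)r^\alpha\qquad\text{for all }x\in\supp\nu,\ r>0 .
\]
The elements of $\U:=\U_0$ are called \emph{uniform}. The \emph{flat} measures are the Haar measures $\ell_e$ of the groups $W_e$, normalised so that $\ell_e\in\U$. A set $\T\subseteq\U_\eta$ is an \emph{invariant family} if it is non-empty and compact, and $\nu_{x,r}\in\T$ whenever $\nu\in\T$, $x\in\supp\nu$ and $r>0$.
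\end{definition}

We fix a metric inducing the weak convergence of Radon measures, and let $\Delta(\nu)$ be the distance of $\nu$ from the compact set of flat measures. Each $\U_\eta$ is compact. By the lower mass bound, if $\nu_j\to\nu$ in $\U_\eta$ then $\supp\nu$ is both the set of limits and the set of cluster points of sequences $x_j\in\supp\nu_j$. In particular, if $P_j$ vanishes on $\supp\nu_j$ and $P_j\to P$ locally uniformly with $P$ continuous, then $P$ vanishes on $\supp\nu$. It also follows that the closure of $\{\nu_{x,r}:x\in\supp\nu,\ r>0\}$ is an invariant family.

The next proposition is standard; see \cite[Lemma 14.7 and Theorem 14.16]{Mat95}, and \cite{Mat05} for groups. Its proof uses only the Lebesgue density theorem, which holds because $\phi$ is asymptotically doubling.

\begin{proposition}\label{prop:tan}
If $0<\Theta^*(\phi,x)\le(1+\eta)\Theta_*(\phi,x)<\infty$ for $\phi$-almost every $x$, then $\Theta_*(\phi,x)^{-1}\Tan(\phi,x)$ is an invariant family in $\U_\eta$ for $\phi$-almost every $x$.
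\end{proposition}

For Theorem \ref{th:ratio} we also need the stable version of Theorem \ref{th:MM}. It is stated in \cite{M2} in terms of a weakly continuous functional that vanishes on multiples of flat measures, and by compactness it takes the following form.

\begin{theorem}[Theorem 3.2, \cite{M2}]\label{th:MMstable}
There is $\varepsilon_1>0$ with the following property. Suppose that for $\phi$-almost every $x$ we have $1\le\Theta_*(\phi,x)\le\Theta^*(\phi,x)\le4$ and $\Delta\le\varepsilon_1$ on $\Theta_*(\phi,x)^{-1}\Tan(\phi,x)$. Then $\phi\ll\mathcal H^{\alpha}$ and $\phi$ is concentrated on countably many intrinsic Lipschitz graphs.
\end{theorem}

\subsection{Uniform measures on hypersurfaces}

The facts of this subsection have counterparts for the Kor\'anyi distance in \cite{CMT,M1}.

\begin{lemma}\label{lem:plane}
Two uniform measures with the same support coincide. If $\nu\in\U$ and $\supp\nu\subseteq W_e$, then $\nu=\ell_e$.
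\end{lemma}

\begin{proof}
The first claim follows from the differentiation theorem for doubling measures. In the second case the same theorem shows that $\nu$ is the restriction of $\ell_e$ to $\supp\nu$. Since $\nu(B(0,r))=\ell_e(B(0,r))$ for all $r$, the two measures are equal.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $\nu\in\U$, let $P$ be a smooth function on an open set $\Omega$ that vanishes on $\Omega\cap\supp\nu$, and set $\mathcal R(P):=\{x\in\Omega:P(x)=0,\ \nabla_HP(x)\neq0\}$. At each $x\in\mathcal R(P)\cap\supp\nu$ the only tangent of $\nu$ is $\ell_e$, with $e$ parallel to $\nabla_HP(x)$. Moreover $\mathcal R(P)\cap\supp\nu$ is a union of connected components of $\mathcal R(P)$.
\end{lemma}

\begin{proof}
Let $x_j\in\supp\nu$ tend to $x$ and let $\rho_j\to0$. By \eqref{eq:first}, every limit point of $\nu_{x_j,\rho_j}$ is supported in $W_e$. Hence $\nu_{x_j,\rho_j}\to\ell_e$ by Lemma \ref{lem:plane}, which gives the first claim.

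It remains to see that $\supp\nu$ is open in $\mathcal R(P)$. Suppose that $y_j\in\mathcal R(P)\setminus\supp\nu$ tend to $x$. Let $x_j$ be a point of $\supp\nu$ nearest to $y_j$ and let $\rho_j:=d(x_j,y_j)$. By \eqref{eq:first}, any limit point of $\delta_{1/\rho_j}(x_j^{-1}y_j)$ lies in $W_e$. It also has distance $1$ from $\supp\ell_e=W_e$, which is absurd.
\end{proof}

\begin{corollary}\label{cor:alg}
Let $\nu\in\U$.
\begin{itemize}
\item[(i)] If $\supp\nu$ lies in the union of $W_e$ and one of its cosets, then $\nu=\ell_e$.
\item[(ii)] If a non-zero polynomial vanishes on $\supp\nu$, then $\nu$ has a flat tangent at some point of its support.
\item[(iii)] Let $P=P(x_1)$ be a polynomial of degree $2$ vanishing on $\supp\nu$. Suppose that $\{P=0,\ \nabla P=0\}\subseteq V_1$ is empty or an affine subspace of codimension at least $2$. Then $\supp\nu$ is the closure of a union of components of $\mathcal R(P)$.
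\end{itemize}
\end{corollary}

\begin{proof}
(i) By Lemma \ref{lem:comp} we have $W_e\subseteq\supp\nu$. By differentiation, the restriction of $\nu$ to $W_e$ is $\ell_e$, and this exhausts the mass of every ball $B(0,r)$.

(ii) Take such a polynomial $P$ of least degree with respect to the dilations. It is not constant, so some horizontal derivative of $P$ is non-zero. That derivative has lower degree, so it does not vanish identically on $\supp\nu$. Now apply Lemma \ref{lem:comp}.

(iii) Otherwise, by Lemma \ref{lem:comp}, a non-empty relatively open part of $\supp\nu$ would lie in cosets of two different vertical hyperplanes. The same lemma would then give two different values for the unique tangent at its points.
\end{proof}

\subsection{The potential of a uniform measure}

Fix a smooth, non-increasing, compactly supported $f:[0,\infty)\to[0,1]$ with $f=1$ near $0$, and let $\Phi(x):=f(\norm x)$. The \emph{potential} of $\nu\in\U$ is:
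\[
F_\nu(x):=\int\Phi(x^{-1}y)\,d\nu(y)=-\int_0^\infty f'(r)\,\nu(B(x,r))\,dr .
\]
It is constant on $\supp\nu$. If $d$ is analytic then $\Phi$ is smooth. If $d=d_{cc}$ then $\Phi$ is Lipschitz in the Euclidean sense and smooth outside the centre, which is $\nu$-null; see Appendix \ref{app}. In both cases $F_\nu$ is differentiable at $0$ and we may differentiate under the integral sign. We set $b_\nu:=\nabla_HF_\nu(0)$. Since $F_\nu(\delta_\rho y)-F_\nu(0)=\rho\ip{b_\nu}{y_1}+o(\rho)$, Lemma \ref{lem:plane} gives:
\begin{equation}\label{eq:b}
\text{if }b_\nu\ne0,\text{ then every element of }\Tan(\nu,0)\text{ is flat.}
\end{equation}

The function $\Phi$ is an average of indicators of balls. Hence its integral over $\{x_1=v\}$ has the form $\psi(\lvert v\rvert)$, where $\psi\geq0$ is Lipschitz and compactly supported, and $\psi(0)>0$.

\begin{proposition}\label{prop:taylor}
Suppose $(\G,d)\ne(\HH^1,d_{cc})$. There is a continuous map $\nu\mapsto q_\nu$ from $\U$ to the $2$-homogeneous polynomials such that, uniformly in $\nu\in\U$ and $\norm x\le1$:
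\begin{equation}\label{eq:taylor}
F_\nu(x)-F_\nu(0)=\ip{b_\nu}{x_1}+q_\nu(x)+O(\norm x^3).
\end{equation}
Moreover $q_{\ell_e}(x)=-c\ip{x_1}{e}^2$ with $c>0$.
\end{proposition}

\begin{proof}
The functions $F_\nu$ form a bounded set in $C^{2,1}_{loc}$. This is clear if $\Phi$ is smooth, and for $d_{cc}$ it is Proposition \ref{prop:C21}. They depend continuously on $\nu$ pointwise, and hence in $C^2_{loc}$. Taylor's formula and the bounds $\lvert x_i\rvert\lesssim\norm x^i$ give \eqref{eq:taylor} and the continuity of $q_\nu$.

Left translation by $x^{-1}$ maps $W_e$ onto a parallel hyperplane and preserves Lebesgue measure. So, with $a:=\ip{x_1}{e}$ and constants $c_1,c_2>0$:
\[
F_{\ell_e}(x)=c_1\int_0^\infty\psi\big(\sqrt{a^2+\rho^2}\big)\rho^{m-2}\,d\rho,\qquad q_{\ell_e}(x)=c_2\,a^2\int_0^\infty\psi'(\rho)\rho^{m-3}\,d\rho .
\]
The last integral equals $-\psi(0)$ if $m=3$ and $-(m-3)\int\psi(\rho)\rho^{m-4}d\rho$ if $m\ge4$. If $m=2$ it is negative as well, because $\psi$ is then non-increasing by hypothesis.
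\end{proof}

In $(\HH^1,d_{cc})$ this integral diverges, and Proposition \ref{prop:H1} takes the place of Proposition \ref{prop:taylor}.

\section{Uniform measures that are almost flat at infinity are flat}\label{sec:gap}

The goal of this section is the following precise form of Theorem \ref{th:gap}.

\begin{theorem}\label{th:gap2}
There is $\varepsilon_0>0$ such that every $\nu\in\U$ having a blow-down $\sigma$ with $\Delta(\sigma)\le\varepsilon_0$ is flat.
\end{theorem}

Subsection \ref{sub:vert} contains the barycentre argument. In Subsection \ref{sub:quad} we study uniform measures supported on quadrics, and in Subsection \ref{sub:gap} we produce the quadrics and conclude.

\subsection{Vertical measures in a half-space}\label{sub:vert}

A measure is \emph{vertical} if it is invariant under left translations by $[\G,\G]=V_2\oplus\dots\oplus V_s$. The next lemma adapts an argument of J. M. Marstrand \cite{Mar}.

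\begin{lemma}\label{lem:half}
Let $\nu\in\U$ be vertical and supported in $\{\ip{x_1}{e}\ge0\}$. If $b_{\nu_{0,r}}=0$ for all $r>0$, then $\ell_e$ is the only blow-down of $\nu$.
\end{lemma}

\begin{proof}
The measure $\nu$ is the product of a measure $\nu'$ on $V_1$ and the Lebesgue measure of $[\G,\G]$. Balls of radius $r$ have $\nu'$-measure $O(r^{m-1})$. The hypothesis gives:
\[
\int\psi'(\lvert z\rvert/r)\,\frac{\ip ze}{\lvert z\rvert}\,d\nu'(z)=0\qquad\text{for all }r>0.
\]
We multiply by $r^{-m}$ and integrate over $[1,R]$. With $t=\lvert z\rvert$, the resulting kernel is:
\[
\int_1^R\psi'(t/r)r^{-m}\,dr=t^{1-m}\int_{t/R}^t\psi'(\rho)\rho^{m-2}\,d\rho .
\]
Let $\supp\psi\subseteq[0,L]$ and $c_0:=\int_0^\infty\psi'(\rho)\rho^{m-2}d\rho$. Integration by parts shows that $c_0<0$. The kernel is $O(1)$ for $t\le L$, equals $c_0t^{1-m}+O(R^{1-m})$ for $L<t\le LR$, and vanishes for $t>LR$. Letting $R\to\infty$ we obtain:
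\[
\int_{\lvert z\rvert>L}\ip ze\,\lvert z\rvert^{-m}\,d\nu'(z)<\infty .
\]
The integrand is non-negative and homogeneous of degree $1-m$. Hence every blow-down is supported in $W_e$, and Lemma \ref{lem:plane} applies.
\end{proof}

\subsection{Uniform measures on quadrics}\label{sub:quad}

The following proposition is the core of the section.

\begin{proposition}\label{prop:cone}
Let $\nu_j\to\ell_e$ in $\U$, and let $q_j$ be $2$-homogeneous polynomials vanishing on $\supp\nu_j$. Suppose that $q_j$ converges to a non-zero semidefinite quadratic form in $x_1$. Then $\nu_j$ is flat for all large $j$.
\end{proposition}

\begin{proof}
Passing to a subsequence, suppose that no $\nu_j$ is flat. Write $x=ae+w$, as a sum of vectors, with $a\in\R$ and $w\in W_e$. The limit form is semidefinite and vanishes on $W_e$, so it is a non-zero multiple of $a^2$. Normalising and completing the square, we may assume:
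\[
q_j=(a-l_j(w_1))^2-h_j(w),\qquad h_j(w)=h_j'(w_1)+\lambda_j(w_2).
\]
Here the linear forms $l_j,\lambda_j$ and the quadratic forms $h_j'$ tend to $0$. By Lemma \ref{lem:plane} we have $h_j\ne0$, so we may assume that $h_j/\lvert h_j\rvert\to h\ne0$. At the points of $\supp\nu_j$ we have $h_j(w)\ge0$, and these supports converge to $W_e$. Hence $h\ge0$ on $W_e$. In particular $h$ does not depend on $w_2$, that is:
\begin{equation}\label{eq:lambda}
\lvert\lambda_j\rvert=o(\lvert h_j'\rvert).
\end{equation}

\emph{Step 1: the support contains only one sheet.} Fix $\bar w\in W_e$ with $h(\bar w)>0$. For large $j$, the zero set of $q_j$ over a small fixed ball around $\bar w$ consists of two disjoint connected sheets $\{G_j^\pm=0\}$, where:
\[
G_j^\pm:=a-l_j\mp\sqrt{h_j}\longrightarrow a\qquad\text{in }C^2 .
\]
Both sheets lie in $\mathcal R(q_j)$. Let $x_j^\pm$ be their points over $\bar w$. By Lemma \ref{lem:comp}, each sheet is contained in $\supp\nu_j$ or disjoint from it. At least one is contained in it, because $\nu_j\to\ell_e$.

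Suppose that both are, for infinitely many $j$, and let $\rho_j:=2\sqrt{h_j(\bar w)}$. By \eqref{eq:first}, locally uniformly in $y$:
\[
\rho_j^{-1}G_j^+(x_j^+\delta_{\rho_j}y)\to\ip{y_1}{e},\qquad \rho_j^{-1}G_j^-(x_j^+\delta_{\rho_j}y)\to1+\ip{y_1}{e}.
\]
So a limit point of $(\nu_j)_{x_j^+,\rho_j}$ is a uniform measure whose support is the union of two distinct parallel hyperplanes. This contradicts Corollary \ref{cor:alg}(i). Therefore, for large $j$, exactly one of $x_j^\pm$ belongs to $\supp\nu_j$. By Lemma \ref{lem:comp}:
\begin{equation}\label{eq:sep}
x_j^+\text{ and }x_j^-\text{ lie in different components of }\mathcal R(q_j).
\end{equation}

\emph{Step 2: $\lambda_j=0$ for large $j$.} Write $q_j(x)=A_j(x_1,x_1)-\lambda_j(x_2)$ with $A_j$ symmetric. Then:
\[
\ip{\nabla_Hq_j(x)}{v}=2A_j(x_1,v)-\tfrac12\lambda_j([x_1,v])=:N_j(x_1,v),\qquad N_j(e,e)=2 .
\]
Suppose that $\lambda_j\neq0$. Then $\{q_j=0\}$ is a graph over $V_1\oplus\ker\lambda_j\oplus V_3\oplus\dots\oplus V_s$. The set $\mathcal R(q_j)$ is the part of this graph over the complement of a subspace, whose codimension is the rank of $N_j$. By \eqref{eq:sep} this rank is $1$. Thus $N_j(x_1,v)=2p(x_1)p'(v)$ for linear forms with $p(e)=p'(e)=1$.

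For $w_1\perp e$, the symmetric and antisymmetric parts of this identity give:
\[
h_j'(w_1)=\tfrac14\big((p-p')(w_1)\big)^2,\qquad 2(p-p')(w_1)=N_j(w_1,e)-N_j(e,w_1)=-\lambda_j([w_1,e]).
\]
So $\lvert h_j'\rvert\lesssim\lvert\lambda_j\rvert^2$, which contradicts \eqref{eq:lambda} for large $j$.

\emph{Step 3: $\nu_j$ is a vertical cone in a half-space.} Now $q_j$ is a quadratic form in $x_1$ of rank at least $2$. By Corollary \ref{cor:alg}(iii), $\supp\nu_j$ is the closure of a union of components of $\mathcal R(q_j)$. Each component is invariant under dilations and under $[\G,\G]$. By Lemma \ref{lem:plane}, $\nu_j$ is vertical and $(\nu_j)_{0,r}=\nu_j$ for all $r$.

We claim that $h_j\ge0$. Otherwise $h_j$ has a simple zero on a segment joining $\bar w$ to a point where $h_j<0$. The two sheets over that segment meet over this zero, at a point of $\mathcal R(q_j)$. This contradicts \eqref{eq:sep}.

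Hence $\mathcal R(q_j)$ consists of the two graphs $a=l_j\pm\sqrt{h_j}$ over $\{h_j>0\}$. If $h_j$ has rank at least $2$, then $\{h_j>0\}$ is connected, and $\supp\nu_j$ is the closure of one of the graphs. If $h_j$ has rank $1$, then $\mathcal R(q_j)$ consists of four half-hyperplanes with a common boundary. Step 1, applied to $\bar w$ and to $-\bar w$, shows that $\supp\nu_j$ is the closure of exactly two of them. In either case $\supp\nu_j$ lies in a vertical half-space.

\emph{Step 4: conclusion.} The measure $\nu_j$ is its own tangent at $0$ and its own blow-down. So it is flat by \eqref{eq:b} if $b_{\nu_j}\ne0$, and by Lemma \ref{lem:half} if $b_{\nu_j}=0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:infinity}
Let $\nu\in\U$ be supported in $\{\ip{b}{x_1}+q(x)=0\}$, where $b\in V_1$ and $q\neq0$ is $2$-homogeneous. If $\nu$ has a flat blow-down, then $\nu$ is flat.
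\end{proposition}

\begin{proof}
Let $\ell_e$ be a blow-down of $\nu$. Then $q$ vanishes on $W_e$, so $q$ is the product of $\ip{x_1}{e}$ and a non-zero linear form in $x_1$. In suitable affine coordinates $u_1,\dots,u_m$ on $V_1$, the equation of the quadric is therefore one of:
\[
u_1^2=\text{const},\qquad u_1^2=u_2,\qquad u_1u_2=u_3,\qquad u_1u_2=1,\qquad u_1u_2=0 .
\]
The first case is Corollary \ref{cor:alg}(i). In the others Corollary \ref{cor:alg}(iii) applies.

In the second and third cases the support is the whole quadric. Its blow-down is a half-hyperplane and a pair of hyperplanes respectively. In the fourth case the support contains a branch of the hyperbola, whose blow-down consists of two half-hyperplanes that do not lie in a common hyperplane. None of these is compatible with a flat blow-down.

In the last case the support is a union of half-hyperplanes with a common boundary, and its blow-down is a translate of it. So the support is a vertical hyperplane.
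\end{proof}

\subsection{Proof of Theorem \ref{th:gap2}}\label{sub:gap}

We argue by contradiction. Suppose that there are non-flat $\nu_j\in\U$ with blow-downs $\sigma_j\to\ell_e$.

\medskip
\emph{The case $(\G,d)\ne(\HH^1,d_{cc})$.} Fix $j$, and let $R_i\to\infty$ be such that $\mu_i:=(\nu_j)_{0,R_i}\to\sigma_j$. For $x\in\supp\nu_j$, apply \eqref{eq:taylor} to $\mu_i$ at the point $\delta_{1/R_i}x$ and multiply by $R_i^2$:
\[
0=R_i\ip{b_{\mu_i}}{x_1}+q_{\mu_i}(x)+O(\norm x^3/R_i).
\]
If $R_ib_{\mu_i}$ were unbounded, then dividing by its length we would find that $\supp\nu_j$ lies in a vertical hyperplane, and $\nu_j$ would be flat. So a subsequence of $R_ib_{\mu_i}$ converges to some $b$, and:
\[
\supp\nu_j\subseteq\{\ip{b}{x_1}+q_{\sigma_j}(x)=0\},\qquad\text{whence}\qquad\supp\sigma_j\subseteq\{q_{\sigma_j}=0\}.
\]
By Proposition \ref{prop:taylor}, $q_{\sigma_j}\to-c\ip{x_1}{e}^2$. For large $j$, Proposition \ref{prop:cone} shows that $\sigma_j$ is flat, and then Proposition \ref{prop:infinity} shows that $\nu_j$ is flat.

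\medskip
\emph{The case $(\HH^1,d_{cc})$.} We use the quantity $M_\nu(\rho)$ of Proposition \ref{prop:H1}, and first prove:
\begin{equation}\label{eq:claim}
\text{if }\mu_i\in\U,\ \rho_i\to0\text{ and }M_{\mu_i}(\rho_i)\to\infty,\text{ then every limit point of }(\mu_i)_{0,\rho_i}\text{ is flat.}
\end{equation}
By Proposition \ref{prop:H1}(ii), on bounded subsets of the support of $(\mu_i)_{0,\rho_i}$ we have:
\[
\rho_i^{-1}\ip{b_{\mu_i}}{x_1}+p_{\mu_i,\rho_i}(x_1)=O(1).
\]
Divide by $\rho_i^{-1}\lvert b_{\mu_i}\rvert+M_{\mu_i}(\rho_i)$. We find that a limit point $\mu$ is supported in $\{\ip b{x_1}+p(x_1)=0\}$, where $p$ is a semidefinite form and $(b,p)\ne0$. If $p=0$ then $\mu$ is flat. Otherwise the blow-downs of $\mu$ are supported in $\{p=0\}$, which lies in a vertical hyperplane. They are therefore flat, and so is $\mu$ by Proposition \ref{prop:infinity}. This proves \eqref{eq:claim}.

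Choose $\tau_j\in\Tan(\sigma_j,0)$. It is again a blow-down of $\nu_j$, say $(\nu_j)_{0,R_i}\to\tau_j$. Suppose that $\tau_j$ is flat. Then Proposition \ref{prop:H1}(i) and \eqref{eq:claim}, with $\mu_i=(\nu_j)_{0,R_i}$ and $\rho_i=1/R_i$, show that $\nu_j$ is flat. Hence no $\tau_j$ is flat.

By \eqref{eq:b} and \eqref{eq:claim}, it follows that $b_{\sigma_j}=0$ and $M_{\sigma_j}(0)<\infty$. Proposition \ref{prop:H1}(iii) then gives $\supp\tau_j\subseteq\{q_{\sigma_j}=0\}$. By part (i) we have $M_{\sigma_j}(0)\to\infty$, so a subsequence of $q_{\sigma_j}/M_{\sigma_j}(0)$ converges to a non-zero semidefinite form in $x_1$.

Finally, choose $\rho_j\to0$ such that $(\sigma_j)_{0,\rho_j}$ is within distance $1/j$ of $\tau_j$. By part (i) and \eqref{eq:claim}, a further subsequence of $\tau_j$ converges to a flat measure. This contradicts Proposition \ref{prop:cone}. \qed

\section{Every invariant family contains a flat measure}\label{sec:flat}

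In this section we prove the following equivalent form of Theorem \ref{th:flat}.

\begin{theorem}\label{th:flat2}
Every invariant family $\T\subseteq\U$ contains a flat measure.
\end{theorem}

Analytic distances are treated in Subsection \ref{sub:an} and the Carnot--Carath\'eodory distance in Subsection \ref{sub:cc}. Both proofs use the next lemma.

\begin{lemma}\label{lem:touch}
Every invariant family in $\U$ contains a measure supported in a vertical half-space.
\end{lemma}

\begin{proof}
Let $\nu$ belong to the family. Since $\alpha<\Q$, we have $\supp\nu\ne\G$. Consider the Euclidean balls that touch $\supp\nu$ from outside. By Bony's theorem \cite[Th\'eor\`eme 2.1]{Bony}, if a smooth vector field is tangent to all these balls at the contact points, then its flow preserves $\supp\nu$. The horizontal left invariant fields cannot all have this property, since $V_1$ generates $\G$.

So there are $x\in\supp\nu$ and a smooth function $P$ with $P\ge0$ on $\supp\nu$, $P(x)=0$ and $\nabla_HP(x)\ne0$. By \eqref{eq:first}, any tangent of $\nu$ at $x$ has the required property.
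\end{proof}

\subsection{Analytic distances: unique continuation}\label{sub:an}

We use three facts on the analytic wave front set $WF_A$. Their use for Radon transforms is due to J. Boman, E. T. Quinto and their coauthors; see \cite{AQ} for spherical means.

\begin{itemize}
\item[(W1)] \cite[Theorem 8.5.5]{Ho}. Let $K(p,y)$ be a distribution such that $WF_A(K)$ contains no covector with vanishing $p$-component, and let $\nu$ be a compactly supported distribution. Then every element of $WF_A(\int K(\cdot,y)\,d\nu(y))$ is the $p$-component of an element of $WF_A(K)$.
\item[(W2)] \cite{Boman}. Let $S$ be a real analytic hypersurface whose conormal bundle does not meet $WF_A(U)$. If the restrictions to $S$ of $U$ and of all its derivatives vanish, then $U=0$ near $S$.
\item[(W3)] \cite[Theorem 8.5.6]{Ho}. Let $p\in\supp U$, and suppose that near $p$ the distribution $U$ vanishes on one side of a $C^2$ hypersurface through $p$. Then the conormal of that hypersurface at $p$ belongs to $WF_A(U)$.
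\end{itemize}

\begin{proof}[Proof of Theorem \ref{th:flat2} for analytic distances]
Suppose that $\T$ contains no flat measure, and take $\nu\in\T$ supported in $\{\ip{x_1}{e}\ge0\}$. For $\beta\in C_c^\infty(0,\infty)$, let $f_\beta(t):=\int_t^\infty\beta$ and:
\[
F^\beta(x):=\int f_\beta(\norm{x^{-1}y})\,d\nu(y)=\int\beta(r)\,\nu(B(x,r))\,dr .
\]
This function is smooth, and constant on $\supp\nu$. Moreover $F^\beta-F^\beta(0)$ vanishes to infinite order at $0$. Indeed, otherwise the first non-zero $\delta_r$-homogeneous term of its Taylor series would vanish on the support of a tangent of $\nu$ at $0$. Corollary \ref{cor:alg}(ii) would then give a flat measure in $\T$.

Let $v\in V_1$ maximise $\ip ve$ under the constraint $\norm v=1$. On $\R\times(0,\infty)$ define:
\[
U(h,r):=\nu(B(-hv,r))-r^\alpha .
\]
Then $U+r^\alpha=\int K(h,r,y)\,d\nu(y)$, where $K$ is the indicator of $\{d(-hv,y)<r\}$. Locally in $(h,r)$, only a compact set of points $y$ matters.

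Since $r>0$, the equation $r=d(-hv,y)$ defines an analytic hypersurface, and $WF_A(K)$ lies in its conormal bundle. The $dr$-component of a conormal vector is never zero, and $h\mapsto d(-hv,y)$ is $1$-Lipschitz. Thus (W1) gives:
\begin{equation}\label{eq:WF}
WF_A(U)\subseteq\{\xi\,dh+\rho\,dr:\ \lvert\xi\rvert\le\lvert\rho\rvert\}.
\end{equation}
In particular $h\mapsto U(h,\cdot)$ is a smooth family of distributions. Its derivatives of all orders vanish at $h=0$, because $\int U(h,r)\beta(r)\,dr=F^\beta(-hv)-F^\beta(0)$. By (W2), $U=0$ near $\{h=0\}$.

We claim that $U=0$ on $\{0<h<r\}$. Suppose that $(h_0,r_0)\in\supp U$ with $0<h_0<r_0$. Choose $0\le g\in C_c^\infty(0,\infty)$ with $g(r_0)=h_0$ and $\lvert g'\rvert<1$. There is a least $t\in(0,1]$ for which the curve $\{h=tg(r)\}$ meets $\supp U$. At a meeting point we have $g(r)>0$, and nearby $U$ vanishes on $\{h<tg(r)\}$. By (W3), $dh-tg'(r)\,dr\in WF_A(U)$, which contradicts \eqref{eq:WF}.

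The measure of a ball is monotone under inclusion, so the claim gives $\nu(B(-v,r))=r^\alpha$ for all $r>1$. Hence the closed ball $C:=\{y:\norm{vy}\le1\}$ has $\nu(C)=1$.

On the other hand $\norm{x_1}=\lim_k\norm{\delta_{1/k}(x^k)}\le\norm x$ for all $x\in\G$. By the choice of $v$, every $y\in C$ therefore satisfies $\ip{v+y_1}{e}\le\ip ve$. The same bound shows that $\norm{vy}\geq1$ on $W_e$. Thus:
\[
C\cap\supp\nu\subseteq\{y\in W_e:\norm{vy}=1\}.
\]
The set on the right is a level set of a non-constant analytic function on $W_e$, so it is $\ell_e$-null. The restriction of $\nu$ to $W_e$ is absolutely continuous with respect to $\ell_e$, because $\nu(B(x,r))\le(2r)^\alpha$ for all $x$. So $\nu(C)=0$, a contradiction.
\end{proof}

\subsection{The Carnot--Carath\'eodory distance: contact variations}\label{sub:cc}

Let $X_k,Y_k,Z$ be the standard left invariant fields of $\HH^n$, with $[X_k,Y_k]=Z$. Define $J$ on $V_1$ by $JX_k=Y_k$ and $JY_k=-X_k$. For a symmetric matrix $T$, written in an orthonormal basis $E_1,\dots,E_{2n}$ of $V_1$, consider the left invariant operator:
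\[
L_T:=\sum_{i,j}T_{ij}\,E_i\,(JE_j).
\]
The equation in the next proposition resembles the Hamiltonian stationarity of R. Schoen and J. Wolfson \cite{SW}.

\begin{proposition}\label{prop:stationary}
Let $\T\subseteq\U$ be an invariant family in $(\HH^n,d_{cc})$ that contains no flat measure. Then there are $\sigma\in\T$ and a positive definite $T$ such that $\int L_Tu\,d\sigma=0$ for all $u\in C_c^\infty(\HH^n)$.
\end{proposition}

\begin{proof}
\emph{Step 1: the potentials are critical on the support.} Let $\nu\in\T$. By \eqref{eq:b} we have $b_\nu=0$. If $n=1$, then $M_\nu(0)<\infty$ by \eqref{eq:claim}. So Proposition \ref{prop:taylor} or \ref{prop:H1}(iii) shows that $q_\nu$ vanishes on the supports of the tangents of $\nu$ at $0$. By Corollary \ref{cor:alg}(ii), $q_\nu=0$.

The coefficient of $x_2$ in $q_\nu$ is $ZF_\nu(0)$. Hence the full differential of $F_\nu$ at $0$ vanishes. Applying this to $\nu_{x,r}$, and writing $\nabla_x$ for the full gradient in $x$, we get:
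\begin{equation}\label{eq:force}
\int f'(d(x,y)/r)\,\nabla_xd(x,y)\,d\nu(y)=0\qquad\text{for all }x\in\supp\nu,\ r>0 .
\end{equation}

\emph{Step 2: a positive matrix.} For $y$ outside the centre, let $\gamma_y$ be the unique unit speed geodesic from $0$ to $y$. We regard its velocity as an element of $V_1$ and set:
\[
T(\nu):=-\int f'(\norm y)\int_0^{\norm y}\dot\gamma_y\otimes\dot\gamma_y\,ds\,d\nu(y).
\]
The integrand is bounded, and continuous outside the centre. So $T(\nu)$ is continuous on $\U$, and it is positive semidefinite.

Suppose that $\ip{T(\nu)e}{e}=0$ for a unit vector $e$. Then $\dot\gamma_y\perp e$, and so $y\in W_e$, for $\nu$-almost every $y$ in the open set $\{f'(\norm y)<0\}$. This set has positive measure, so $\nu$ has a flat tangent by Lemma \ref{lem:comp}. By compactness, there is therefore $c>0$ with $T(\nu)\ge cI$ for all $\nu\in\T$.

\emph{Step 3: variation of the distance.} Given $u\in C_c^\infty$, consider the field:
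\[
\xi:=uZ+\sum_k\big((Y_ku)X_k-(X_ku)Y_k\big).
\]
For $E\in V_1$ the bracket $[E,\xi]$ is horizontal, and $\ip{E}{[E,\xi]}=E(JE)u=L_{E\otimes E}u$. So the flow of $\xi$ preserves horizontal curves, and it changes the length of a unit speed curve $\gamma$ at the rate $\int (L_{\dot\gamma\otimes\dot\gamma}u)(\gamma)\,ds$.

If $x^{-1}y$ is not central, then $d$ is smooth near $(x,y)$. Along the flow, the distance is bounded by the length of the image of the geodesic $\gamma$ from $x$ to $y$, with equality at time $0$. Hence:
\begin{equation}\label{eq:variation}
\nabla_xd(x,y)\cdot\xi(x)+\nabla_yd(x,y)\cdot\xi(y)=\int_0^{d(x,y)}(L_{\dot\gamma\otimes\dot\gamma}u)(\gamma(s))\,ds .
\end{equation}

Fix $\nu\in\T$ and integrate \eqref{eq:variation} against $-r^{-\alpha-1}f'(d(x,y)/r)\,d\nu(x)\,d\nu(y)$. The left side gives $0$, by \eqref{eq:force} and the symmetry of $d$. On the right side we evaluate the second derivatives of $u$ at $x$ instead of $\gamma(s)$, which costs $O(r)$. We obtain:
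\[
\int(L_{T(\nu_{x,r})}u)(x)\,d\nu(x)=O(r)\qquad\text{as }r\to0 .
\]
Let $T(x)$ be a weak$^*$ limit point in $L^\infty(\nu)$ of the bounded functions $x\mapsto T(\nu_{x,r})$. Then $T(x)\ge cI$ almost everywhere, and $\int (L_{T(x)}u)(x)\,d\nu(x)=0$ for all $u\in C_c^\infty$.

Let $x_0$ be a Lebesgue point of $T(\cdot)$. The operators $L_T$ are left invariant and homogeneous. So any $\sigma\in\Tan(\nu,x_0)$ satisfies the conclusion with $T=T(x_0)$.
\end{proof}

\begin{proposition}[Liouville theorem]\label{prop:liouville}
Let $\sigma\in\U$ and let $T$ be positive definite. Suppose that $\int L_Tu\,d\sigma=0$ for all $u\in C_c^\infty(\HH^n)$. Then there are $p_j\in\supp\sigma$ such that $\sigma_{p_j,1}$ converges to a vertical measure.
\end{proposition}

\begin{proof}
\emph{Step 1: normal form.} Write $T=T_++T_-$, where $T_+$ commutes and $T_-$ anticommutes with $J$. Since $[E,JE]=\lvert E\rvert^2Z$, we have $L_{T_+}=\frac12(\tr T)Z$. After a unitary change of basis, $T_-=\sum_k s_k(X_k\otimes X_k-Y_k\otimes Y_k)$ with $s_k\ge0$. Thus $L_{T_-}=\sum_k s_k(2Y_kX_k+Z)$.

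Let $S:=\mathrm{diag}(s_1,\dots,s_n)$. By positivity, $\frac12\tr T-\tr S=\sum_k\ip{TY_k}{Y_k}>0$. Therefore:
\begin{equation}\label{eq:normal}
\tfrac12L_T=\sum_ks_kY_kX_k+cZ,\qquad\text{where}\quad c:=\tfrac12\tr S+\tfrac14\tr T>\tr S .
\end{equation}
In this proof we use polarised coordinates $(x,y,t)\in\R^n\times\R^n\times\R$, in which:
\[
(x,y,t)(x',y',t')=(x+x',y+y',t+t'+x\cdot y'),\qquad X_k=\partial_{x_k},\quad Y_k=\partial_{y_k}+x_k\partial_t,\quad Z=\partial_t .
\]
Let a hat denote the Fourier transform in $(y,t)$, with dual variables $(\zeta,\lambda)$. It turns $\frac12L_T$ into $i\lambda(D+c)$, where $D:=\sum_ks_k(x_k+\zeta_k/\lambda)\partial_{x_k}$.

\emph{Step 2: a flow of test functions.} Let $\mathcal S_0$ be the space of functions $u$ with $\hat u\in C_c^\infty(\{\lambda\ne0\})$. For $u\in\mathcal S_0$ and $\tau\ge0$, define $u_\tau\in\mathcal S_0$ by:
\[
\hat u_\tau(x,\zeta,\lambda):=\hat u\big(e^{-\tau S}x-(I-e^{-\tau S})\zeta/\lambda,\ \zeta,\ \lambda\big).
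\]
Then $\partial_\tau\hat u_\tau=-D\hat u_\tau$, and so $\partial_\tau(e^{-c\tau}u_\tau)=-\frac12L_T(Z^{-1}u_\tau)$. Since $\sigma$ has polynomial growth, the hypothesis extends to Schwartz functions. By left invariance we get:
\begin{equation}\label{eq:flow}
\int u(p^{-1}q)\,d\sigma(q)=e^{-c\tau}\int u_\tau(p^{-1}q)\,d\sigma(q)\qquad\text{for all }p\in\HH^n,\ \tau\ge0 .
\end{equation}

The functions $\hat u(x-(I-e^{-\tau S})\zeta/\lambda,\zeta,\lambda)$, for $\tau\geq0$, form a bounded set in $C_c^\infty$. So for every $N$:
\[
\lvert u_\tau(x,y,t)\rvert\le C_N(1+\lvert e^{-\tau S}x\rvert)^{-N}(1+\lvert y\rvert+\lvert t\rvert)^{-N}.
\]
The right side changes by a bounded factor when $(x,y,t)$ is multiplied on the \emph{left} by an element of $B(0,1)$. Unit balls have bounded $\sigma$-measure. Hence, uniformly in $q$ and $\tau$:
\begin{equation}\label{eq:L1}
\int\lvert u_\tau(p^{-1}q)\rvert\,d\sigma(p)\lesssim\int\sup_{b\in B(0,1)}\lvert u_\tau(bg)\rvert\,dg\lesssim e^{\tau\tr S}.
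\end{equation}

\emph{Step 3: averaging over the support.} We integrate the absolute value of \eqref{eq:flow} over $p\in B(0,R)$ with respect to $\sigma$. For fixed $\tau$, the pairs with $d(p,q)\ge R$ contribute $o(R^\alpha)$, because $u_\tau$ is a Schwartz function. For the other pairs $q\in B(0,2R)$, and we apply \eqref{eq:L1}. This gives:
\[
\limsup_{R\to\infty}R^{-\alpha}\int_{B(0,R)}\Big\lvert\int u\,d\sigma_{p,1}\Big\rvert\,d\sigma(p)\lesssim e^{-(c-\tr S)\tau}.
\]
By \eqref{eq:normal}, letting $\tau\to\infty$ shows that the left side is $0$.

Fix a countable subset of $\mathcal S_0$ that is dense in the Schwartz topology. By a diagonal argument there are $p_j\in\supp\sigma$ such that $\sigma_{p_j,1}$ converges to some $\sigma'\in\U$ that annihilates this subset, and hence all of $\mathcal S_0$.

Let $a(x,y)$ be a function whose Fourier transform in $y$ lies in $C_c^\infty$. The push-forward of $a\sigma'$ to the $t$-axis has Fourier transform supported at $0$, so it is a polynomial. Its mass on unit intervals is bounded, so it is a multiple of Lebesgue measure. Such functions $a$ are dense in the Schwartz space, and therefore $\sigma'$ is vertical.
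\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flat2} for $d_{cc}$]
Suppose that $\T$ contains no flat measure. By Propositions \ref{prop:stationary} and \ref{prop:liouville} it contains a vertical measure. So its vertical elements form an invariant family, and by Lemma \ref{lem:touch} one of them, say $\nu$, is supported in a vertical half-space. By \eqref{eq:b} we have $b_{\nu_{0,r}}=0$ for all $r$. By Lemma \ref{lem:half}, $\nu$ has a flat blow-down. This blow-down belongs to $\T$, a contradiction.
\end{proof}

\section{Conclusions and discussion of the results}\label{sec:end}

We now combine Theorems \ref{th:gap2} and \ref{th:flat2} through the connectedness argument of \cite{Pr}, and then comment on the hypotheses.

\subsection{Main results}

\begin{proposition}\label{prop:final}
For every $\varepsilon\in(0,\varepsilon_0]$ there is $\eta\in(0,1)$ with the following property. If $0<\Theta^*(\phi,x)\le(1+\eta)\Theta_*(\phi,x)<\infty$ for $\phi$-almost every $x$, then $\Delta\le\varepsilon$ on $\Theta_*(\phi,x)^{-1}\Tan(\phi,x)$ for $\phi$-almost every $x$.
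\end{proposition}

\begin{proof}
We first choose $R>1$ and $\eta>0$ such that:
\begin{itemize}
\item[(a)] if $\nu\in\U_\eta$ and $\Delta(\nu_{0,r})\le\varepsilon$ for all $r\in[1,R]$, then $\Delta(\nu)<\varepsilon$.
\end{itemize}
If this were impossible, compactness would give $\nu\in\U$ with $\Delta(\nu)=\varepsilon$ and $\Delta(\nu_{0,r})\le\varepsilon$ for all $r\ge1$. This contradicts Theorem \ref{th:gap2}. Decreasing $\eta$, we can also ensure that:
\begin{itemize}
\item[(b)] every $\nu\in\U_\eta$ has a rescaling $\sigma=\nu_{y,t}$, with $y\in\supp\nu$, such that $\Delta(\sigma_{0,r})<\varepsilon$ for all $r\in[1,R]$.
\end{itemize}
Indeed, the measures with this property form an open subset of $\U_1$. This subset contains $\U=\bigcap_\eta\U_\eta$ by Theorem \ref{th:flat2}.

Let $x$ be a point at which Proposition \ref{prop:tan} applies. The function $g(r):=\Delta(\Theta_*(\phi,x)^{-1}\phi_{x,r})$ is continuous. By (b) and invariance, there are arbitrarily small $r$ such that $g<\varepsilon$ on $[r,Rr]$.

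Suppose that $\limsup_{r\to0}g(r)>\varepsilon$. Starting from each such $r$, decrease the scale until $g$ first equals $\varepsilon$. This gives $t_j\to0$ with $g(t_j)=\varepsilon$ and $g\le\varepsilon$ on $[t_j,Rt_j]$. A limit point of $\Theta_*(\phi,x)^{-1}\phi_{x,t_j}$ then contradicts (a).
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main} and \ref{th:cc}]
If (i) holds, then Proposition \ref{prop:final} applies for every $\varepsilon$. So at almost every point all tangents are Haar measures of vertical hyperplanes, and Theorem \ref{th:MM} gives (ii).

The converse is known for every homogeneous distance. At almost every point, the tangents of a $C^1_\G$-rectifiable measure are Haar measures of a single vertical hyperplane, and its lower and upper densities are positive and finite \cite[\S3.2]{M2}. Vertical hyperplanes are complemented subgroups, so the density exists almost everywhere by \cite{AM1}.
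\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ratio}]
Take $\eta$ from Proposition \ref{prop:final} with $\varepsilon=\min\{\varepsilon_0,\varepsilon_1\}$. For $k\in\mathbb Z$, let $\phi_k$ be the restriction of $2^{-k}\phi$ to $\{2^k\le\Theta_*<2^{k+1}\}$. By the Lebesgue density theorem, $\phi_k$ and $2^{-k}\phi$ have the same densities and tangents at $\phi_k$-almost every point. So Theorem \ref{th:MMstable} applies to each $\phi_k$.
\end{proof}

\subsection{Discussion of the results}

The radial symmetry plays no role in Subsection \ref{sub:an}, so Theorem \ref{th:flat} holds for every analytic distance. Elsewhere it is used only to check that $q_{\ell_e}\ne0$ and in Lemma \ref{lem:half}. For polynomial norms the second use can be avoided.

\begin{theorem}
Let $d$ be a homogeneous distance on $\G$, not necessarily radial, such that $\norm\cdot^D$ is a polynomial for some $D\geq1$. If $q_{\ell_e}\neq0$ for every unit vector $e\in V_1$, then the conclusions of Theorems \ref{th:main} and \ref{th:ratio} hold.
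\end{theorem}

\begin{proof}
The form $q_{\ell_e}$ is a multiple of $\ip{x_1}{e}^2$ for any such distance. So only Step 4 of Proposition \ref{prop:cone} needs a change. As in \cite{KiP}, the support of $\nu\in\U$ is the set where all the analytic functions $x\mapsto\int\exp(-t\norm{x^{-1}y}^D)\,d\nu(y)$, for $t>0$, take the same value as at $0$. Hence, if the support contains a half-line, it contains the whole line.

The vertical cone $\supp\nu_j$ of Step 3 is therefore symmetric under $x\mapsto-x$. It lies in a vertical half-space, so it lies in the boundary of that half-space. Thus $\nu_j$ is flat.
\end{proof}

We do not treat the Density Problem for exponents other than $\Q-1$. In codimension $1$, our method does not reach the box distance of \cite{M2}, nor the Carnot--Carath\'eodory distance of a general Carnot group. In both cases we have no second order expansion of the potential.

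\appendix

\section{The Carnot--Carath\'eodory distance near the centre}\label{app}

We write the points of $\HH^n$ in exponential coordinates as $y=(z,t)\in\R^{2n}\times\R$. The norm of $d_{cc}$ is analytic outside the centre $\{z=0\}$. Each point outside the centre is joined to $0$ by a unique geodesic, which depends continuously on it; see \cite{HZ}. The sphere of radius $r$ is given by:
\[
\lvert z\rvert=r\,\frac{\sin\theta}{\theta},\qquad t=r^2\,\frac{\theta-\sin\theta\cos\theta}{4\theta^2},\qquad\theta\in[-\pi,\pi].
\]
The right sides define a local diffeomorphism in $(r,\theta)$ near $\theta=\pm\pi$. So near the punctured centre the norm is a smooth function of $(\lvert z\rvert,t)$. At $\theta=\pi$, with $t$ fixed, we find $dr=r\,d\theta/\pi=-d\lvert z\rvert$. Hence $\norm{(z,t)}=\sqrt{4\pi\lvert t\rvert}-\lvert z\rvert+O(\lvert z\rvert^2)$ for $t\neq0$.

A smooth function of $(\lvert z\rvert,t)$ with no linear term in $\lvert z\rvert$ is of class $C^{2,1}$. We can therefore write:
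\begin{equation}\label{eq:split}
\Phi=\Phi_0+\lvert z\rvert\chi,\qquad \Phi_0\in C_c^{2,1},\qquad 0\le\chi\in C_c^\infty,\qquad \chi(0,t)=-f'\big(\sqrt{4\pi\lvert t\rvert}\big)\not\equiv0 .
\end{equation}

For $\rho\le1$, a bounded part of the tube $\{\lvert z-z_0\rvert<\rho\}$ is covered by $O(\rho^{-2})$ balls of radius $\rho$. Since $\alpha=2n+1$, every $\nu\in\U$ satisfies:
\begin{equation}\label{eq:tube}
\nu\big(B(0,R)\cap\{\lvert z-z_0\rvert<\rho\}\big)\le C_R\,\rho^{2n-1}.
\end{equation}
In particular the cosets of the centre are $\nu$-null.

\begin{proposition}\label{prop:C21}
If $n\ge2$, then $\{F_\nu:\nu\in\U\}$ is bounded in $C^{2,1}_{loc}$.
\end{proposition}

\begin{proof}
The claim is clear for the contribution of $\Phi_0$. Split $\lvert z\rvert\chi$ into smooth pieces supported where $\lvert z\rvert\approx2^{-j}$, with $C^3$ norm $O(2^{2j})$. By \eqref{eq:tube}, the $j$-th piece contributes a function of local $C^3$ norm $O(2^{(3-2n)j})$. These bounds are summable.
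\end{proof}

\begin{proposition}\label{prop:H1}
Let $n=1$. For $\nu\in\U$ and $\rho\ge0$, set $M_\nu(\rho):=\int_{\lvert z\rvert>\rho}\chi\lvert z\rvert^{-1}\,d\nu$.
\begin{itemize}
\item[(i)] If $\nu_j\to\ell_e$ in $\U$ and $\rho_j\to0$, then $M_{\nu_j}(\rho_j)\to\infty$.
\item[(ii)] There are positive semidefinite forms $p_{\nu,\rho}$ on $V_1$, of trace $M_\nu(\rho)/2$, such that for every $L\geq1$, uniformly in $\nu$:
\[
F_\nu(x)-F_\nu(0)=\ip{b_\nu}{x_1}+p_{\nu,\rho}(x_1)+O_L(\rho^2)\qquad\text{whenever }\norm x\le L\rho\le1/2 .
\]
\item[(iii)] If $M_\nu(0)<\infty$, then $F_\nu(x)-F_\nu(0)=\ip{b_\nu}{x_1}+q_\nu(x)+o(\norm x^2)$ for a $2$-homogeneous polynomial $q_\nu$. It is the sum of a positive semidefinite form in $x_1$ of trace $M_\nu(0)/2$ and a polynomial whose coefficients are bounded independently of $\nu$.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\chi$ does not vanish identically on the centre, we have $M_{\ell_e}(0)=\infty$. Part (i) follows because $\nu\mapsto M_\nu(\rho)$ is lower semicontinuous for each fixed $\rho$.

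For the other two parts we use \eqref{eq:split}. The contribution of $\Phi_0$ has a second order expansion with bounded coefficients and remainder $O(\norm x^3)$. It remains to expand $x\mapsto\lvert z-x_1\rvert\chi(x^{-1}y)$ for $\norm x\le L\rho$. Only a fixed bounded set of points $y=(z,t)$ matters.

The $2$-homogeneous term of its Taylor series is:
\[
q_y(x)=\chi(y)\frac{\det(z,x_1)^2}{2\lvert z\rvert^3}+q_y'(x),
\]
where the coefficients of $q_y'$ are bounded uniformly in $y$. If $\lvert z\rvert>2L\rho$, the remainder after this term is $O_L(\rho^3\chi(y)\lvert z\rvert^{-2}+\rho^3\lvert z\rvert^{-1})$. If $\lvert z\rvert\le2L\rho$, the increment of the function and its linear term are both $O_L(\rho\chi(y)+\rho^2)$. The same bound holds for $q_y(x)$ when $\rho<\lvert z\rvert\leq2L\rho$.

We integrate in $y$, keeping the linear term for all $y$ and the term $q_y$ for $\lvert z\rvert>\rho$. By \eqref{eq:tube}, the total error is $O_L(\rho^2E_\nu(\rho))$, where:
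\[
E_\nu(\rho):=\rho\log(1/\rho)+\int\chi\min\{\rho^{-1},\rho\lvert z\rvert^{-2}\}\,d\nu .
\]
Again by \eqref{eq:tube}, $E_\nu(\rho)$ is bounded uniformly in $\nu$ and $\rho$. This proves (ii), with:
\[
p_{\nu,\rho}(x_1):=\int_{\lvert z\rvert>\rho}\chi\,\frac{\det(z,x_1)^2}{2\lvert z\rvert^3}\,d\nu .
\]

Finally, suppose that $M_\nu(0)<\infty$. Since $\min\{\rho^{-1},\rho\lvert z\rvert^{-2}\}\le\lvert z\rvert^{-1}$, dominated convergence gives $E_\nu(\rho)\to0$ as $\rho\to0$. It also shows that $\int_{\lvert z\rvert>\rho}q_y\,d\nu$ converges. Taking $\rho=\norm x$ proves (iii).
\end{proof}

\end{document}
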